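\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Ball Averages on Amenable Groups]{The Ball Averaging Problem for Amenable Groups of Exponential Growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study ergodic averages over word-metric balls in amenable groups of exponential growth. First, we show that these averages have the strong sweeping-out property in lamplighter groups, in solvable Baumslag--Solitar groups, and in the groups $\Z^d\rtimes\Z$ defined by hyperbolic matrices. This holds for every finite generating set and every free action. Second, we give a metabelian group of exponential growth whose balls satisfy the Pointwise Ergodic Theorem in $L^p$ for all $p>1$. For another generating set of the same group, the theorem fails even for indicator functions.
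\end{abstract}

\maketitle

\section{Introduction}

For a group $\Gamma$ with a finite symmetric generating set $S$, let $B_r$ denote the set of products of at most $r$ generators. When $\Gamma$ acts on a probability space $(X,\mathcal B,\mu)$ preserving the measure, the most direct analogues of Birkhoff's averages are
\[
\beta_rf(x)=\frac1{|B_r|}\sum_{g\in B_r}f(gx).
\]
Deciding for which groups and word metrics these averages converge almost everywhere is the \emph{ball averaging problem}, a central theme of Nevo's survey \cite{Ne}. For groups of polynomial growth there is a complete answer, which goes back to Calder\'on \cite{Ca} and does not depend on the generators:

\begin{theorem}[See \cite{Ne,Te}]\label{thm:poly}
Suppose $\Gamma$ has polynomial growth. Then for every $S$, every ergodic action and every $f\in L^1(\mu)$, the averages $\beta_rf$ converge to $\int f\,d\mu$ almost everywhere.
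\end{theorem}

Much is also known for non-amenable groups. In free groups, averages over spheres of even radius converge for $f\in L^p$, $p>1$ \cite{NS,Bu}, though not for all $f\in L^1$ \cite{Ta}. Maximal inequalities for balls in many other non-amenable groups are proved in \cite{FN}. Between these classes lie the amenable groups of exponential growth, for which the problem is left open in \cite{Ne}. Their balls do not form a F{\o}lner sequence, so Lindenstrauss's theorem \cite{Li} does not apply, and their regular representation has no spectral gap.

Our first result settles the problem for the classical examples of such groups, with respect to all word metrics (see Section \ref{sec:background} for definitions):

\begin{theorem}\label{thm:negative}
Let $\Gamma$ be one of the following groups:
\begin{enumerate}[(i)]
\item a lamplighter group $F\wr\Z$, with $F$ a non-trivial finitely generated abelian group;
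\item a Baumslag--Solitar group $\Z[1/k]\rtimes\Z$, with $k\ge2$;
\item a group $\Z^d\rtimes_\tau\Z$, where $\tau\in GL_d(\Z)$ has no eigenvalue of modulus one.
\end{enumerate}
Then for every finite symmetric generating set and every free $\Gamma$-system, there is a dense $G_\delta$ family of sets $E\in\mathcal B$ such that
\begin{equation}\label{eq:sweep}
\limsup_{r\to\infty}\beta_r1_E(x)=1\quad\text{and}\quad\liminf_{r\to\infty}\beta_r1_E(x)=0\qquad\text{for a.e. }x.
\end{equation}
\end{theorem}

Conclusion \eqref{eq:sweep} is called the \emph{strong sweeping-out property}. The idea of the proof is taken from Loyd \cite{Lo}, who established this property for the averages $\frac1N\sum_{n\le N}f(T^{\Omega(n)}x)$, where $\Omega(n)$ counts the prime factors of $n$. She regroups the average according to the value of $\Omega(n)$. By the Hardy--Ramanujan Theorem, the resulting weights live on a window that is short compared with its distance from the origin, and a Rokhlin tower then produces divergence, as for the moving averages of \cite{BJR}.

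Each group in Theorem \ref{thm:negative} carries a homomorphism $\varphi:\Gamma\to\Z$, the projection to the cyclic factor, and we let it play the role of $\Omega$. What has to be supplied is a Hardy--Ramanujan Theorem for balls:

\begin{theorem}\label{thm:normal}
Let $\Gamma$ be as in Theorem \ref{thm:negative} and let $S$ be any finite symmetric generating set. Then there are $\lambda>1$ and $c>0$ such that $|B_r|\asymp\lambda^r$ and, for every $\eta>0$,
\begin{equation}\label{eq:normal}
\lim_{r\to\infty}\frac1{|B_r|}\,\#\Big\{g\in B_r:\big||\varphi(g)|-cr\big|>\eta r\Big\}=0.
\end{equation}
\end{theorem}

For the standard generators of a lamplighter group, this can be extracted from the explicit description of word length in \cite{Pa}. For arbitrary generators no such description is available. The closest result we know in that generality is that $\ker\varphi$ has density zero in the balls of a wreath product \cite{HKZ}. We prove Theorems \ref{thm:negative} and \ref{thm:normal} in Section \ref{sec:negative}.

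One might now expect that exponential growth always prevents convergence in an amenable group. In Section \ref{sec:positive}, we show that it does not. Fix a prime $q$ and let
\[
G=\F_q[z,z^{-1},(z+1)^{-1}]\rtimes\Z^2,
\]
where $\Z^2$ acts through multiplication by $z$ and $z+1$. This is the characteristic $q$ version of Baumslag's metabelian group \cite{Ba}. It is amenable and has exponential growth. It also has a generating set $S_{DL}$ whose Cayley graph is a Diestel--Leader graph built from three trees \cite{BNW}.

\begin{theorem}\label{thm:positive}
Equip $G$ with the generating set $S_{DL}$, and let $1<p<\infty$. Then for every ergodic $G$-system and every $f\in L^p(\mu)$, we have $\|\sup_r|\beta_rf|\|_p\ll_p\|f\|_p$ and
\[
\lim_{r\to\infty}\beta_rf=\int_Xf\,d\mu
\]
almost everywhere and in $L^p(\mu)$. The same holds for averages over spheres.
\end{theorem}

To our knowledge, this is the first finitely generated amenable group of exponential growth for which word-metric balls are shown to satisfy the pointwise, or even the mean, ergodic theorem. The proof uses the same regrouping, now along the homomorphism $G\to\Z^2$. This time the weights spread over a two-dimensional region and are nearly translation invariant. We do not know whether Theorem \ref{thm:positive} has an analogue in $L^1$.

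In contrast with Theorem \ref{thm:poly}, the choice of generators matters:

\begin{theorem}\label{thm:dependence}
There is a finite symmetric generating set $S'$ of $G$ for which the conclusion of Theorem \ref{thm:negative} holds in every free $G$-system.
\end{theorem}

Thus the ball averaging problem has no answer in terms of the group alone. The same is true of the Hardy--Littlewood maximal inequality:

\begin{corollary}\label{cor:HL}
The centered Hardy--Littlewood maximal operator of $(G,S_{DL})$ is bounded on $\ell^p(G)$ for every $p>1$. That of $(G,S')$ is unbounded on $\ell^p(G)$ for every $p<\infty$.
\end{corollary}

\section{Background Material}\label{sec:background}

\subsection{Measure-preserving actions}

A \emph{$\Gamma$-system} is a standard probability space $(X,\mathcal B,\mu)$ with a measure-preserving action of $\Gamma$. It is \emph{ergodic} if every invariant set has measure $0$ or $1$, and \emph{free} if almost every point has trivial stabilizer. For a subgroup $P\le\Gamma$, we write $\E_P$ for the conditional expectation onto the $P$-invariant sets. If $P$ is finite, then $\E_Pf(x)=|P|^{-1}\sum_{a\in P}f(ax)$.

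We use two classical convergence theorems. Let $1<p<\infty$.
\begin{itemize}
\item (Doob) If $P_0\le P_1\le\cdots$ are subgroups with union $P$, then $f\mapsto\sup_m\E_{P_m}|f|$ is bounded on $L^p$, and $\E_{P_m}f\to\E_Pf$ almost everywhere and in $L^p$.
\item (Wiener) For an action of $\Z^2$, the operator $f\mapsto\sup_{r\ge1}r^{-2}\sum_{\|h\|\le r}|f(hx)|$ is bounded on $L^p$. If $\Delta_r\subseteq\{\|h\|\le r\}$ is a F{\o}lner sequence with $|\Delta_r|\gg r^2$, then the averages of $f\in L^p$ over $\Delta_r$ converge to $\E_{\Z^2}f$ almost everywhere.
\end{itemize}
For divergence, we need the Rokhlin Lemma for amenable groups:

\begin{theorem}[Ornstein--Weiss \cite{OW}]\label{thm:OW}
Let $\Gamma$ be countable and amenable, and let $(X,\mathcal B,\mu)$ be a free $\Gamma$-system. For every finite $B\subseteq\Gamma$ and $\epsilon>0$, there are finite sets $F_1,\dots,F_n\subseteq\Gamma$ and sets $V_1,\dots,V_n\in\mathcal B$ with the following properties. The sets $gV_i$, for $1\le i\le n$ and $g\in F_i$, are pairwise disjoint, their union has measure at least $1-\epsilon$, and $\#\{g\in F_i:Bg\subseteq F_i\}\ge(1-\epsilon)|F_i|$ for each $i$.
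\end{theorem}

We give $\mathcal B$, modulo null sets, the complete metric $\mu(E\triangle E')$. The next lemma is a special case of a result of del Junco and Rosenblatt \cite{JR}.

\begin{lemma}\label{lem:Baire}
Suppose that for all $\epsilon>0$ and $R\in\N$ there is $E\in\mathcal B$ with $\mu(E)<\epsilon$ and
\begin{equation}\label{eq:Baire}
\mu\Big\{x:\sup_{r\ge R}\beta_r1_E(x)>1-\epsilon\Big\}>1-\epsilon.
\end{equation}
Then \eqref{eq:sweep} holds for a dense $G_\delta$ family of sets.
\end{lemma}

\begin{proof}
For fixed $\epsilon$ and $R$, the sets satisfying \eqref{eq:Baire} form an open family. It is dense, because it is closed under taking supersets and has members of arbitrarily small measure. Intersect these families over rational $\epsilon$ and all $R$, and then intersect the result with its image under complementation.
\end{proof}

\subsection{Word metrics}

Let $|g|$ denote the word length of $g$ and set $\Sigma_n=\{g:|g|=n\}$. A word of length $|g|$ representing $g$ is a \emph{geodesic}. Since $\Sigma_{n+m}\subseteq\Sigma_n\Sigma_m$, Fekete's lemma gives, for infinite $\Gamma$, a number $\lambda\ge1$ such that $u_n:=|\Sigma_n|\lambda^{-n}$ satisfies
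\begin{equation}\label{eq:Fekete}
u_n\ge1,\qquad u_{n+m}\le u_nu_m,\qquad u_n=e^{o(n)}.
\end{equation}

\subsection{Abelian-by-cyclic groups}

Each group in Theorem \ref{thm:negative} has the form $A\rtimes\langle t\rangle$, where $A$ is abelian and $tat^{-1}=\tau a$. In case (i), $\tau$ is the shift on $A=\bigoplus_\Z F$, and in case (ii) it is multiplication by $k$. We write $A$ additively and put $g=a(g)t^{\varphi(g)}$. We call $\varphi(g)$ the \emph{height} of $g$. If $g=s_1\cdots s_n$ and $h_j=\varphi(s_1\cdots s_j)$, then
\begin{equation}\label{eq:word}
a(g)=\sum_{j=0}^{n-1}\tau^{h_j}a(s_{j+1}).
\end{equation}
The only features of the three families that we use are the following.

\begin{lemma}\label{lem:groups}
Let $\Gamma$ be as in Theorem \ref{thm:negative}.
\begin{enumerate}[(a)]
\item There are $b\in A$ and $L\in\N$ such that the sums $b_J=\sum_{j\in J}\tau^jb$, over finite sets $J\subseteq L\Z$, are distinct. In particular, $\lambda>1$.
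\item Let $Y\subseteq A$ be finite and $\epsilon>0$. Let $V_\pm$ be the set of all sums $\sum_{j=0}^{n-1}\tau^{\pm h_j}y_j$ with $n\ge0$, $y_j\in Y$ and integers $h_j\ge\epsilon j$. Then $(V_+-V_+)\cap(V_--V_-)$ is finite.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) In case (i), take $L=1$ and a non-zero $b$ supported at one point. In case (ii), take $L=1$ and $b=1$. In case (iii), $\tau$ has an eigenvalue $\zeta$ with $|\zeta|>1$. Choose a non-zero linear form $\psi$ on $\C^d$ with $\psi\tau=\zeta\psi$, a vector $b\in\Z^d$ with $\psi(b)\ne0$, and $L$ with $|\zeta|^L\ge2$. Then the numbers $\psi(b_J)$ are distinct. In all cases, the $2^n$ elements $b_J$ with $J\subseteq\{L,2L,\dots,nL\}$ have length $O(n)$, so $\lambda>1$.

(b) In case (i), suppose the elements of $Y$ are supported in $[-\rho,\rho]$. Elements of $V_+$ are supported in $[-\rho,\infty)$ and elements of $V_-$ in $(-\infty,\rho]$. Hence an element of the intersection is supported in $[-\rho,\rho]$, and only terms with $\epsilon j\le h_j\le2\rho$ affect its values there. In case (ii), the elements of $V_+$ have a common denominator and $V_-$ is bounded in $\R$. In case (iii), split $\R^d$ into the stable and unstable subspaces of $\tau$. Summing geometric series, we see that $V_+$ has bounded stable component and $V_-$ has bounded unstable component. The intersection is therefore a bounded subset of $\Z^d$.
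\end{proof}

\section{Divergence for Every Generating Set}\label{sec:negative}

In Sections \ref{subsec:flat}--\ref{subsec:normal}, $\Gamma$ is as in Theorem \ref{thm:negative}, $S$ is fixed, and $D=\max_{s\in S}\varphi(s)\ge1$. Constants may depend on $\Gamma$ and $S$.

The counting arguments borrow from two sources. Inserting a pattern and concatenating ``bridges'' are standard devices for self-avoiding walks \cite{MS}. The principle that a growth gap leads to purely exponential growth is familiar from groups with contracting elements \cite{Ya}.

\subsection{Elements of Small Height}\label{subsec:flat}

We first show that elements of small height are exponentially rare.

\begin{lemma}\label{lem:gap}
There are $\epsilon\in(0,1/2)$ and $\delta,C>0$ such that for all $n$,
\[
\#\{g\in\Sigma_n:|\varphi(g)|\le2\epsilon n\}\le C\lambda^ne^{-\delta n}.
\]
\end{lemma}

A word of height zero crosses each level twice. We exploit this by inserting an element on the way out and cancelling it on the way back.

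\begin{proof}
It suffices to show that $\limsup_n|A\cap B_n|^{1/n}<\lambda$. Indeed, an element $g$ counted in the lemma is determined by $\varphi(g)$ and $a(g)$, we have $|a(g)|\le(1+2\epsilon|t|)n$, and we may take $\epsilon$ small.

Fix a geodesic for each $a\in A\cap B_n$, and let $\eta>0$. Suppose first that all its prefixes have height in $[-\eta n,\eta n]$. By \eqref{eq:word}, $a$ is determined by the number of occurrences of each pair $(h_j,s_{j+1})$. There are $N\le|S|(2\eta n+1)$ possible pairs, and so at most $\binom{n+N}{N}$ such elements $a$. We fix $\eta$ so small that this is at most $\lambda^{n/2}$ for large $n$.

Let $A_n$ be the set of remaining elements. Each $a\in A_n$ can be written as $vw^{-1}$, where $v$ and $w$ are words of total length at most $n$, $\varphi(v)=\varphi(w)$, and $|\varphi(v)|>\eta n$. Fix one such expression. Let $b$ and $L$ be as in Lemma \ref{lem:groups}(a). Put $k=\lfloor\kappa n\rfloor$ for a small $\kappa>0$, and let $J$ be any set of $k$ multiples of $L$ lying between $0$ and $\varphi(v)$.

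For each $j\in J$, the word $v$ has a prefix whose height $h$ satisfies $|j-h|\le D$. Inserting a geodesic for $\tau^{j-h}b$ after this prefix multiplies $v$ on the left by $\tau^jb$. It costs at most $C_1:=\max_{|i|\le D}|\tau^ib|$ letters and does not change the heights at the other letters. Doing this for all $j\in J$, in both words, gives elements $v_J=b_Jv$ and $w_J=b_Jw$ with
\[
|v_J|+|w_J|\le n+2C_1k,\qquad v_Jw_J^{-1}=a.
\]
The last equality holds because $A$ is abelian. Thus the pair $(v_J,w_J)$ determines $a$, then $v$, and then $J$. Counting pairs with \eqref{eq:Fekete}, we obtain
\[
|A_n|\binom{\lfloor\eta n/L\rfloor}{k}\le\lambda^{n+2C_1k}e^{o(n)}.
\]
For large $n$, the binomial coefficient is at least $(\eta/2L\kappa)^k$. Choosing $\kappa$ with $\eta/(2L\kappa)\ge e\lambda^{2C_1}$, we conclude that $|A_n|\le\lambda^ne^{-\kappa n+o(n)}$.
\end{proof}

We fix these values of $\epsilon$, $\delta$ and $C$ until the end of Section \ref{subsec:normal}. An element $g$ is called \emph{flat} if $|\varphi(g)|\le2\epsilon|g|$.

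\subsection{The Growth of Spheres}

Call a word \emph{rising} if, for every $j$, its prefix and its suffix of length $j$ both have height at least $\epsilon j$. Call an element rising if some rising word, not necessarily geodesic, represents it. A product of rising elements is rising, and a rising element of height $h$ has length at most $h/\epsilon$. For a set $Y\subseteq\Gamma$, define its \emph{mass} by
\[
\nu(Y)=\sum_{g\in Y}\lambda^{-|g|}.
\]

\begin{lemma}\label{lem:rising}
There is $Q\ge1$ with the following properties.
\begin{enumerate}[(a)]
\item For all $g\in\Gamma$ and $h\ge0$, there are at most $Q$ pairs $(x,y)$ of rising elements with $xy=g$ and $\varphi(x)=h$.
\item For all $h\ge0$, the rising elements of height $h$ have mass at most $Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) If $(x,y)$ and $(x',y')$ are two such pairs, then $x'^{-1}x=y'y^{-1}$. This element lies in $A$, and it equals both $a(x'^{-1})-a(x^{-1})$ and $a(y')-a(y)$. Apply Lemma \ref{lem:groups}(b) with $Y=a(S)$. By \eqref{eq:word}, we have $a(y),a(y')\in V_+$ and $a(x^{-1}),a(x'^{-1})\in V_-$. So $x'^{-1}x$ lies in a fixed finite set.

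(b) Let $W(h)$ be the mass in question. By (a) and the triangle inequality, $W(h)W(h')\le QW(h+h')$. Hence for fixed $h$,
\[
(W(h)/Q)^k\le W(kh)\le\sum_{n\le kh/\epsilon}u_n=e^{o(k)}.
\]
Letting $k\to\infty$ gives $W(h)\le Q$.
\end{proof}

Next we show that most elements of positive height are close to rising ones. Let $K\ge D/\epsilon$ be an integer. Call $g$ \emph{$K$-regular} if $|g|\ge K$ and some geodesic for $g$ has no flat prefix or suffix of length at least $K$. Such elements have non-zero height, and the notion is invariant under inversion. By Lemma \ref{lem:gap}, for $n\ge K$,
\begin{equation}\label{eq:irregular}
\nu\{g\in\Sigma_n:g\text{ is not $K$-regular}\}\le2C\sum_{j=K}^ne^{-\delta j}u_{n-j}.
\end{equation}
Fix $s\in S$ with $\varphi(s)=D$, and put $\hat g=s^{4K}gs^{4K}$. The map $g\mapsto\hat g$ is injective, changes lengths by at most $8K$, and adds $8KD$ to heights.

\begin{lemma}\label{lem:pad}
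If $g$ is $K$-regular and $\varphi(g)>0$, then $\hat g$ is rising.
\end{lemma}

\begin{proof}
Let $h_j$ be the heights of the prefixes of the given geodesic. For $j\ge K$ we have $|h_j|>2\epsilon j\ge2D$. Since $|h_{j+1}-h_j|\le D$, these $h_j$ all have the sign of $\varphi(g)$. For $j<K$ we have $h_j\ge-DK$. Thus $h_j\ge\epsilon j-2DK$ for all $j$. The initial factor $s^{4K}$ makes up the deficit, as $4K(D-\epsilon)\ge2DK$, and each letter of the final factor adds $D\ge\epsilon$. Suffixes are treated in the same way.
\end{proof}

\begin{prop}\label{prop:growth}
We have $U:=\sup_nu_n<\infty$.
\end{prop}

\begin{proof}
Choose $K$ with $2C\sum_{j\ge K}e^{-\delta j}\le1/2$. By Lemmas \ref{lem:pad} and \ref{lem:rising}(b), the $K$-regular elements of $B_R$ have mass at most $2\lambda^{8K}QDR$. Summing \eqref{eq:irregular} over $n\le R$ gives
\[
\sum_{n\le R}u_n\le\sum_{n<K}u_n+2\lambda^{8K}QDR+\frac12\sum_{n\le R}u_n.
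\]
Hence $\sum_{n\le R}u_n\ll R+1$. By \eqref{eq:Fekete}, $u_R^{1/2}\le(u_j+u_{R-j})/2$ for $0\le j\le R$. Averaging over $j$ shows that $u_R$ is bounded.
\end{proof}

In particular, for $Y\subseteq\Sigma_m$ and $0\le i\le n-m$,
\begin{equation}\label{eq:Gibbs}
\nu\big(\Sigma_n\cap\Sigma_iY\Sigma_{n-m-i}\big)\le U^2\nu(Y).
\end{equation}
In other words, a rare word rarely occupies a given position in a geodesic.

\subsection{The Normal Order of the Height}\label{subsec:normal}

The sums $Z_n(\theta)=\sum_{g\in\Sigma_n}e^{\theta\varphi(g)}$ are submultiplicative in $n$, so
\[
P(\theta):=\lim_{n\to\infty}\frac1n\log Z_n(\theta)=\inf_n\frac1n\log Z_n(\theta).
\]
The function $P$ is convex and even, and $P(0)=\log\lambda$. Let $c\in[0,D]$ be its right derivative at $0$. We first show that a fixed proportion of $\Sigma_n$ has height close to $cn$.

\begin{lemma}\label{lem:atom}
We have $c>0$. Moreover, for every $\eta>0$,
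\begin{enumerate}[(a)]
\item $\nu\{g\in\Sigma_n:\varphi(g)>(c+\eta)n\}\to0$ as $n\to\infty$;
\item $\nu\{g\in\Sigma_n:|\varphi(g)-cn|\le\eta n\}\ge1/(5U)$ for all large $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), choose $\theta>0$ with $P(\theta)\le\log\lambda+\theta(c+\eta/2)$. The mass in question is at most $\lambda^{-n}Z_n(\theta)e^{-\theta(c+\eta)n}\le e^{-\theta\eta n/2+o(n)}$.

For (b), convexity gives $Z_n(\theta)\ge e^{nP(\theta)}\ge\lambda^ne^{\theta cn}$ for all $\theta>0$. Taking $\theta=\log(2U)/(\eta n)$, we obtain
\[
1\le\lambda^{-n}\sum_{g\in\Sigma_n}(2U)^{(\varphi(g)-cn)/(\eta n)}.
\]
The terms with $\varphi(g)<(c-\eta)n$ contribute at most $1/2$. The terms with $\varphi(g)>(c+\eta)n$ are bounded by $(2U)^{D/\eta}$, so by (a) they contribute $o(1)$. Each remaining term is at most $2U$, and (b) follows. Finally, (b) and Lemma \ref{lem:gap} rule out $c=0$.
\end{proof}

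It remains to exclude elements that climb more slowly. If they had positive mass at one scale, they would have positive mass at many smaller scales. Attaching these to the elements of Lemma \ref{lem:atom}(b) would produce more elements than Proposition \ref{prop:growth} allows.

\begin{proof}[Proof of Theorem \ref{thm:normal}]
By \eqref{eq:Fekete} and Proposition \ref{prop:growth}, $|B_r|\asymp\lambda^r$. Thus $|B_{r-j}|\ll\lambda^{-j}|B_r|$, and it suffices to prove \eqref{eq:normal} for spheres. Suppose it fails. By Lemma \ref{lem:atom}(a) and symmetry, there is $\eta\in(0,c)$ such that for infinitely many $n$,
\begin{equation}\label{eq:slow}
\nu\{g\in\Sigma_n:|\varphi(g)|\le(c-\eta)n\}\ge\eta.
\end{equation}
We consider only such $n$. Put $\gamma=\eta/(100D)$, and call $g$ \emph{slow} if $|\varphi(g)|\le(c-\eta/2)|g|$. We claim that there is $c_1\in(0,1/(5U)]$ such that, for large $n$,
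\begin{equation}\label{eq:scales}
\nu\{g\in\Sigma_m:g\text{ is slow}\}\ge c_1\qquad\text{whenever }\sqrt n\le m\le2\gamma n.
\end{equation}

To prove this, fix a geodesic for each element counted in \eqref{eq:slow}. By \eqref{eq:Gibbs} and Lemma \ref{lem:gap}, those containing a flat subword of length at least $\sqrt n$ have mass $O(n^2e^{-\delta\sqrt n})$. Discard them, leaving mass at least $\eta/2$. In a remaining geodesic, every subword of length $m$ has height exceeding $2\epsilon m$ in absolute value. Sliding the subword by one letter changes its height by at most $2D$, so for large $n$ all these heights have the same sign.

Cut the geodesic into $k=\lfloor n/m\rfloor\ge8D/\eta$ blocks $g_1,\dots,g_k$ of length $m$ and a shorter remainder. Then
\[
\sum_{i=1}^k|\varphi(g_i)|\le(c-\eta)n+Dm\le(c-\eta)km+2Dm\le(c-3\eta/4)km.
\]
Hence at least a proportion $\eta/(4c)$ of the blocks are slow. For some position $i$, therefore, the elements whose $i$-th block is slow have mass at least $\eta^2/(8c)$. Now \eqref{eq:Gibbs} gives \eqref{eq:scales}.

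Choose $K$ so that the right side of \eqref{eq:irregular} is at most $c_1/2$ on every sphere, and set $c_2=\lambda^{-8K}c_1/(16D)$. Define the \emph{defect} of $g$ by $\partial(g)=c|g|-\varphi(g)$, and note that $\partial(\hat g)=\partial(g)+O(K)$. Fix $J\in\N$ and let $n$ be large in terms of $J$. The constants $K$ and $c_2$ do not depend on $J$.

For $1\le i\le J$, consider the slow $K$-regular elements $g$ of positive height with $\gamma^in\le|g|\le2\gamma^in$. By \eqref{eq:scales} and symmetry, they have mass at least $c_1/4$ in each sphere, and so at least $c_1\gamma^in/8$ in total. Their heights take at most $2D\gamma^in$ values, and their defects lie in $[\eta\gamma^in/2,\,2D\gamma^in]$. Select the height of largest mass and apply Lemma \ref{lem:pad}. We obtain a set $X_i\subseteq B_n$ of rising elements, all of one height, with
\[
\nu(X_i)\ge c_2,\qquad\eta\gamma^in/3\le\partial(x)\le3D\gamma^in\quad(x\in X_i).
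\]
Next apply Lemma \ref{lem:atom}(b), with $\eta\gamma^J/30$ in place of $\eta$, to all spheres of radius between $n$ and $2n$. After discarding the elements that are not $K$-regular, Lemma \ref{lem:pad} gives a set $Y\subseteq B_{3n}$ of rising elements with
\[
\nu(Y)\ge c_2n,\qquad|\partial(y)|\le\eta\gamma^Jn/12\quad(y\in Y).
\]

For $x\in X_i$ and $y\in Y$, we have
\[
c(|x|+|y|)-\varphi(xy)=\partial(x)+\partial(y)\in[\eta\gamma^in/4,\ 4D\gamma^in].
\]
These intervals are disjoint for distinct $i$. So the product $g=xy$ and the number $\ell=|x|+|y|\ge|g|$ together determine $i$. By Lemma \ref{lem:rising}(a), they then leave at most $Q$ choices for $(x,y)$. Therefore
\[
Jc_2^2n\le\sum_{i=1}^J\nu(X_i)\nu(Y)\le Q\sum_{g\in B_{4n}}\sum_{\ell\ge|g|}\lambda^{-\ell}\le\frac{QU\lambda}{\lambda-1}(4n+1).
\]
For $J$ large, this is a contradiction.
\end{proof}

\subsection{The Sweeping-Out Property}

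We now carry out the tower argument of \cite{Lo}. Since balls are symmetric, the weights occupy two windows, near $cr$ and $-cr$, and the small set must contain both at once. We arrange this by using a small set with a large sumset.

\begin{prop}\label{prop:sweep}
Let $\Gamma$ be a finitely generated amenable group with a word metric. Suppose that \eqref{eq:normal} holds for some homomorphism $\varphi:\Gamma\to\Z$, some $c>0$ and all $\eta>0$. Then in every free $\Gamma$-system, \eqref{eq:sweep} holds for a dense $G_\delta$ family of sets.
\end{prop}

\begin{proof}
We verify the hypothesis of Lemma \ref{lem:Baire}. Given $\epsilon\in(0,1)$, choose an integer $M>12/\epsilon$, and let
\[
\Theta=\{j/M^2:0\le j<M\}\cup\{j/M:0\le j<M\}\subseteq\R/\Z.
\]
Then $\Theta+\Theta$ contains every multiple of $M^{-2}$. The set $I$ of points at distance at most $3M^{-2}$ from $\Theta$ has Lebesgue measure at most $12/M<\epsilon$. By \eqref{eq:normal}, for every sufficiently large $R\ge M^2$ and every $r\in[R,2R]$, more than $(1-\epsilon)|B_r|$ elements $g\in B_r$ satisfy
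\begin{equation}\label{eq:window}
\big||\varphi(g)|-cr\big|\le cRM^{-2}.
\end{equation}

Apply Theorem \ref{thm:OW} with $B_{2R}$ and $\epsilon/3$. Define $k:X\to\Z$ to equal $\varphi(g)$ on each level $gV_i$, and $0$ elsewhere. On a set $X'$ of measure greater than $1-\epsilon$, we have $k(gx)=k(x)+\varphi(g)$ for all $g\in B_{2R}$. For $\omega\in\R/\Z$, put
\[
\xi(x)=\frac{k(x)}{cR}+\omega\in\R/\Z,\qquad E=\{x:\xi(x)\in I\}.
\]
Averaging over $\omega$, we find a value for which $\mu(E)<\epsilon$.

Let $x\in X'$. Choose $\sigma,\sigma'\in\Theta$ with $\sigma+\sigma'$ within $M^{-2}$ of $2\xi(x)$. Then choose an integer $r\in[R,2R]$ with $\xi(x)+r/R$ within $M^{-2}$ of $\sigma$. It follows that $\xi(x)-r/R$ is within $2M^{-2}$ of $\sigma'$. If $g\in B_r$ satisfies \eqref{eq:window}, then $\xi(gx)$ is within $M^{-2}$ of one of the points $\xi(x)\pm r/R$, and so $gx\in E$. Hence $\beta_r1_E(x)>1-\epsilon$, which proves \eqref{eq:Baire}.
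\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:negative}]
The groups are solvable, hence amenable. Combine Theorem \ref{thm:normal} with Proposition \ref{prop:sweep}.
\end{proof}

\section{Ball Averages on Baumslag's Group}\label{sec:positive}

\subsection{The Diestel--Leader Metric}

We recall the construction of \cite{BNW}. Let $A=\F_q[z,z^{-1},(z+1)^{-1}]$, and let $H$ be the multiplicative group generated by $z$ and $z+1$. We regard $G=AH$ as the group of maps $\xi\mapsto u\xi+a$ of the field $\F_q(z)$, where $u\in H$ and $a\in A$. This map is the element $au$.

Let $v_1,v_2,v_3$ be the orders of vanishing at $0,-1,\infty$. The homomorphism $\varphi=(\varphi_1,\varphi_2,\varphi_3)$ given by $\varphi_i(au)=v_i(u)$ maps $H$ isomorphically onto
\[
\Lambda=\{h\in\Z^3:h_1+h_2+h_3=0\}.
\]
We write $u^h$ for the element of $H$ corresponding to $h$. For $k\in\Z$, define additive subgroups of $\F_q(z)$ by
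\[
O_1^k=\{v_1\ge k\},\qquad O_2^k=\{v_2\ge k\},\qquad O_3^k=\{v_3\ge k+1\}.
\]
Partial fractions give $A=P_1\oplus P_2\oplus P_3$, where
\[
P_1=z^{-1}\F_q[z^{-1}],\qquad P_2=(z+1)^{-1}\F_q[(z+1)^{-1}],\qquad P_3=\F_q[z].
\]
Here $\F_q(z)=P_i\oplus O_i^0$, and $P_j\subseteq O_i^0$ for $j\ne i$. For $m\ge0$, the group $P_{i,m}=P_i\cap O_i^{-m}$ has order $q^m$.

For each $i$, the cosets of the groups $O_i^k$ form a tree $\mathcal T_i$ under inclusion. A coset of $O_i^k$ has \emph{height} $k$. It has one neighbor below it and $q$ neighbors above it. An element $g\in G$ acts on $\mathcal T_i$, raising heights by $\varphi_i(g)$.

The vertices of the \emph{Diestel--Leader graph} are the triples in $\mathcal T_1\times\mathcal T_2\times\mathcal T_3$ whose heights sum to zero. An edge moves one coordinate a step up and another a step down. Since $A\to\prod_i\F_q(z)/O_i^0$ is a bijection, $G$ acts simply transitively on the vertices. Let $o=(O_1^0,O_2^0,O_3^0)$, and let $S_{DL}$ consist of the $6q$ elements $g$ for which $go$ is adjacent to $o$. The graph is connected (see the proof of Lemma \ref{lem:length}), so $S_{DL}$ generates $G$ and $|g|$ is the distance from $o$ to $go$.

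The geodesic in $\mathcal T_i$ from $o_i$ to $go_i$ descends $m_i$ steps to a vertex that we call its \emph{bottom}, and then ascends $l_i$ steps. Thus $l-m=\varphi(g)$, and we set
\[
n=m_1+m_2+m_3=l_1+l_2+l_3.
\]
The elements with given $m$ and $l$ form a \emph{cell}. If $g=(a_1+a_2+a_3)u^h$ with $a_i\in P_i$, then $m_i$ is the least integer $m'\ge\max(0,-h_i)$ with $a_i\in P_{i,m'}$. So the cell consists of the elements with $h=l-m$ and
\begin{equation}\label{eq:cell}
a_i\in P_{i,m_i}\ \text{ if }m_il_i=0,\qquad a_i\in P_{i,m_i}\setminus P_{i,m_i-1}\ \text{ if }m_il_i>0.
\end{equation}
Its size is $q^n(1-1/q)^{\#\{i:\,m_il_i>0\}}$, which lies between $q^n/8$ and $q^n$.

The word length was computed by Stein and Taback \cite{ST}. We give a short proof of the form we need.

\begin{lemma}\label{lem:length}
With the minimum taken over all orderings $(i,j,k)$ of $\{1,2,3\}$,
\[
|g|=\min_{(i,j,k)}\big(m_i+l_k+\max(n,\ m_j+l_j)\big).
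\]
\end{lemma}

\begin{proof}
Consider a path of length $r$ from $o$ to $go$. Each coordinate visits its bottom. Order the indices so that the times of first visit satisfy $t_i\le t_j\le t_k$. There are at least $m_i+m_j$ downward moves by time $t_j$, and at least $l_j+l_k$ upward moves after it. Hence $r\ge m_i+l_k+m_j+l_j$.

Now count all $r$ upward moves. By time $t_i$, coordinates $j$ and $k$ have together risen by $m_i$. So at least $m_i$ upward moves are made by coordinates that have not yet reached their bottoms. After time $t_k$, coordinates $i$ and $j$ together fall by $l_k$. So coordinates that have already reached their bottoms make at least $l_k$ downward moves, and therefore at least $n+l_k$ upward moves. Hence $r\ge m_i+l_k+n$.

Conversely, fix an ordering, and fix an ascending ray in $\mathcal T_i$ from the bottom through $go_i$. We build a path in four stages.
\begin{enumerate}
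\item Move $i$ down $m_i$ steps, while $k$ moves up.
\item Move $j$ down $m_j$ steps, while $i$ moves up its ray.
\item Move $k$ down $m_i+m_k$ steps to its bottom, move $j$ up $l_j$ steps to $go_j$, and move $i$ along its ray to the vertex $l_i+l_k$ steps above its bottom.
\item Move $k$ up $l_k$ steps to $go_k$, while $i$ moves down to $go_i$.
\end{enumerate}
In the third stage, each coordinate moves monotonically and the changes in height sum to zero, so the moves can be paired into $\max(m_i+m_k,l_j)$ edges. The total length is $m_i+l_k+\max(n,m_j+l_j)$.
\end{proof}

\subsection{The Weights on a Sphere}

We now regroup $\Sigma_r$ by the value of $\varphi$. For an ordering $\pi=(i,j,k)$ and integers $\alpha,\alpha'\ge0$, let $\mathcal D_r(\pi,\alpha,\alpha')$ be the union of the cells with
\[
m_i=\alpha,\quad l_k=\alpha',\quad n=r-\alpha-\alpha',\quad m_j,l_j\ge\sqrt r,\quad m_j+l_j\le n-\sqrt r.
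\]
Such a cell is determined by $(m_j,l_j)$. If $\alpha,\alpha'\le\sqrt r$, then also $m_k,l_i\ge\sqrt r$, and so all these cells have the same size. On each cell, $h=l-m$ satisfies
\[
h_i=n-\alpha-\alpha'-l_j,\qquad h_k=m_j+\alpha+\alpha'-n.
\]
Hence, for fixed $(\pi,\alpha,\alpha')$, the map $\varphi$ matches these cells bijectively with the points of $\Lambda$ in a triangle. We call this set of points $\Delta_r$. The sets $\Delta_r$ form a F{\o}lner sequence in $\Lambda$, with $|\Delta_r|\sim r^2/2$ and $\|h\|_\infty\le r$ on $\Delta_r$.

\begin{lemma}\label{lem:weights}
\leavevmode
\begin{enumerate}[(a)]
\item For all $r\ge1$ and $h\in\Lambda$, we have $\#\{g\in\Sigma_r:\varphi(g)=h\}\ll|\Sigma_r|/r^2$.
\item There are numbers $\epsilon_K\to0$ with the following property. For each $K$ and all large $r$, the sets $\mathcal D_r(\pi,\alpha,\alpha')$ with $\alpha,\alpha'\le K$ are disjoint subsets of $\Sigma_r$, and they cover all but $\epsilon_K|\Sigma_r|$ of its elements.
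\end{enumerate}
\end{lemma}

\begin{proof}
Let $\alpha,\alpha'\le K$ and $\sqrt r>2K$. On $\mathcal D_r(\pi,\alpha,\alpha')$, the ordering $\pi$ gives the value $r$ in Lemma \ref{lem:length}, and every other ordering gives at least $n+\sqrt r>r$. So these sets lie in $\Sigma_r$ and are disjoint. Taking $\alpha=\alpha'=0$ shows that $|\Sigma_r|\gg r^2q^r$.

Consider a cell in $\Sigma_r$ with $n=r-s$. For a minimizing ordering,
\begin{equation}\label{eq:s}
s=m_i+l_k+\max(0,\ m_j+l_j-n).
\end{equation}
In particular, $0\le m_i,l_k\le s$. The ordering and the values of $m_i$, $l_k$, $n$ and $h$ determine the cell. Hence for each $h$ there are at most $6(s+1)^2$ such cells, each of size at most $q^{r-s}$. Summing over $s$ proves (a).

Since $\varphi$ takes $O(r^2)$ values on $\Sigma_r$, the same count shows that the cells with $s>K$ make up a proportion $O\big(\sum_{s>K}(s+1)^2q^{-s}\big)$ of the sphere. Finally, suppose that a cell with $s\le K$ is not covered. By \eqref{eq:s}, one of $m_j$, $l_j$ and $|m_j+l_j-n|$ is then at most $\sqrt r$. There are $O_K(r^{3/2})$ such cells, and they contain $o(|\Sigma_r|)$ elements. This proves (b).
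\end{proof}

\subsection{Proof of Theorem \ref{thm:positive}}

On $\mathcal D_r(\pi,\alpha,\alpha')$ the parameter $m_i$ stays bounded, so the averages over its cells do not become invariant under all of $A$. The next lemma shows that averaging over $H$ makes up for this.

\begin{lemma}\label{lem:limit}
Let $\alpha\ge0$ and $B=A\cap O_i^{-\alpha}=P_{i,\alpha}\oplus P_j\oplus P_k$. In an ergodic $G$-system, $\E_H\E_Bf=\int f\,d\mu$ for all $f\in L^2(\mu)$.
\end{lemma}

\begin{proof}
Taking adjoints, it suffices to show that $\E_Bw$ is constant for every $H$-invariant $w\in L^2(\mu)$. The groups $B^{(m)}=A\cap O_i^{-m}$, $m\ge\alpha$, increase from $B$ to $A$, and they are conjugate to one another by elements of $H$. Hence $\|\E_{B^{(m)}}w\|_2$ does not depend on $m$. These are nested orthogonal projections, so $\E_{B^{(m)}}w$ itself does not depend on $m$. Letting $m\to\infty$ gives $\E_Bw=\E_Aw$. As $A$ is normal, this function is invariant under both $A$ and $H$, and is therefore constant.
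\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:positive}]
Let $\sigma_rf$ denote the average over $\Sigma_r$. Each $\beta_r$ is a convex combination of $\sigma_0,\dots,\sigma_r$, in which the weight of any fixed sphere tends to zero. So it suffices to treat $\sigma_r$. Define
\[
M_if=\sup_m\E_{P_{i,m}}|f|,\qquad M_Hf(x)=\sup_{r\ge1}\frac1{r^2}\sum_{h\in\Lambda,\ \|h\|_\infty\le r}|f(u^hx)|.
\]
By \eqref{eq:cell}, the average of $f(gx)$ over a cell is
\begin{equation}\label{eq:cellavg}
(T_{1,m_1}T_{2,m_2}T_{3,m_3}f)(u^{l-m}x),
\end{equation}
where $T_{i,m}$ stands for $\E_{P_{i,m}}$ in the first case of \eqref{eq:cell}, and for $(q\E_{P_{i,m}}-\E_{P_{i,m-1}})/(q-1)$ in the second. These operators commute. In either case, $|T_{i,m}f|\le2M_if$, and $T_{i,m}f\to\E_{P_i}f$ almost everywhere as $m\to\infty$. Lemma \ref{lem:weights}(a) now gives
\begin{equation}\label{eq:maximal}
\sup_r|\sigma_rf|\ll M_HM_1M_2M_3f,
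\end{equation}
and the maximal inequality follows from those of Doob and Wiener.

It remains to prove almost everywhere convergence for bounded $f$. The general case then follows by density, and norm convergence follows by domination. By Lemma \ref{lem:weights}(b), it is enough to fix $\pi=(i,j,k)$, $\alpha$ and $\alpha'$, and to show that the averages of $f(gx)$ over $\mathcal D_r=\mathcal D_r(\pi,\alpha,\alpha')$ tend to $\int f\,d\mu$ almost everywhere.

For large $r$, the case of \eqref{eq:cell} that occurs at each index is the same for all cells of $\mathcal D_r$, and does not depend on $r$. With the corresponding meaning of the operators $T$, put
\[
F=T_{i,\alpha}\E_{P_j}\E_{P_k}f,\qquad e_R=\sup_{m,m'\ge R}|T_{i,\alpha}T_{j,m}T_{k,m'}f-F|.
\]
Then
\[
e_R\le4M_iM_j\Big(\sup_{m'\ge R}|(T_{k,m'}-\E_{P_k})f|\Big)+2M_i\Big(\sup_{m\ge R}|(T_{j,m}-\E_{P_j})\E_{P_k}f|\Big),
\]
so $\|e_R\|_2\to0$ by Doob's theorem and dominated convergence. The cells of $\mathcal D_r$ have equal size and satisfy $m_j,m_k\ge\sqrt r$. By \eqref{eq:cellavg}, for every $R$,
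\[
\limsup_{r\to\infty}\Big|\frac1{|\mathcal D_r|}\sum_{g\in\mathcal D_r}f(gx)-\frac1{|\Delta_r|}\sum_{h\in\Delta_r}F(u^hx)\Big|\ll M_He_R(x).
\]
Since $\|M_He_R\|_2\to0$, the left side vanishes almost everywhere. By Wiener's theorem, the averages over $\Delta_r$ converge almost everywhere to $\E_HF$. Finally, $F$ is a linear combination, with coefficients summing to one, of functions $\E_Bf$ with $B$ as in Lemma \ref{lem:limit}. Hence $\E_HF=\int f\,d\mu$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:dependence}}

We add generators that make one direction of travel faster than the others. This collapses the triangles $\Delta_r$ to two short windows.

\begin{proof}[Proof of Theorem \ref{thm:dependence}]
Let $S_0$ be the cell with $m=(0,2,0)$ and $l=(2,0,0)$. Set $S'=S_{DL}\cup S_0\cup S_0^{-1}$, and let $B_r'$ be the corresponding balls. A letter of $S_0$ moves the first coordinate two steps up, in any way, and the second coordinate two steps down. So $B_r'$ contains the cell with $m=(0,2r,0)$ and $l=(2r,0,0)$, and $|B_r'|\ge q^{2r}$.

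Let $g\in B_r'$ and put $s=2r-n$. Take an $S'$-word of length at most $r$ for $g$, and replace each letter of $S_0^{\pm1}$ by two edges that fix the third coordinate. If the word had $e$ letters from $S_{DL}$, the resulting path has length at most $2r-e$. Its length is at least $n$, so $0\le e\le s$. Hence $m_3,l_3\le s$. Moreover, by Lemma \ref{lem:length}, some ordering satisfies
\[
m_i,l_k\le s,\qquad m_j+l_j\le n+s.
\]
We claim that either $m_1,l_2\le3s$ or $m_2,l_1\le3s$. If $j=3$, this is immediate. If $i=3$, then $l_j=n-l_3-l_k\ge n-2s$, so $m_j\le3s$. If $k=3$, then $m_j\ge n-2s$, so $l_j\le3s$. This proves the claim.

Consequently $|\varphi_1(g)|=2r+O(s)$. For each $s$ there are $O((s+1)^4)$ possible cells, each of size at most $q^{2r-s}$. It follows that
\begin{equation}\label{eq:tight}
\lim_{K\to\infty}\ \sup_r\frac1{|B_r'|}\,\#\Big\{g\in B_r':\big||\varphi_1(g)|-2r\big|>K\Big\}=0.
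\end{equation}
Thus Proposition \ref{prop:sweep} applies with $\varphi_1$ and $c=2$.
\end{proof}

\begin{remark}
For $S'$, even the mean ergodic theorem fails. Let $G$ act through $\varphi_1$ on a Bernoulli shift, and let $f$ be a function of mean zero whose shifts are orthonormal. By \eqref{eq:tight}, some value of $\varphi_1$ is taken on a proportion of $B_r'$ that is bounded below. So $\|\beta_rf\|_2$ does not tend to zero.
\end{remark}

\begin{proof}[Proof of Corollary \ref{cor:HL}]
Inequality \eqref{eq:maximal} and the maximal inequalities of Doob and Wiener also hold for the action of $G$ on itself with counting measure. This gives the first statement. If the operator for $S'$ were bounded on $\ell^p(G)$, then since $G$ is amenable, Calder\'on's transference principle (see \cite{Ne}) would give $\|\sup_r\beta_r1_E\|_p\ll\mu(E)^{1/p}$ in every $G$-system. By Theorem \ref{thm:dependence}, in a free system the left side equals $1$ for sets $E$ of arbitrarily small measure.
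\end{proof}

\begin{thebibliography}{BNW}

\bibitem[BNW]{BNW} L.~Bartholdi, M.~Neuhauser and W.~Woess, \emph{Horocyclic products of trees}, J. Eur. Math. Soc. 10 (2008), 771--816.

\bibitem[Ba]{Ba} G.~Baumslag, \emph{A finitely presented metabelian group with a free abelian derived group of infinite rank}, Proc. Amer. Math. Soc. 35 (1972), 61--62.

\bibitem[BJR]{BJR} A.~Bellow, R.~Jones and J.~Rosenblatt, \emph{Convergence for moving averages}, Ergodic Theory Dynam. Systems 10 (1990), 43--62.

\bibitem[Bu]{Bu} A.~I.~Bufetov, \emph{Convergence of spherical averages for actions of free groups}, Ann. of Math. 155 (2002), 929--944.

\bibitem[Ca]{Ca} A.~P.~Calder\'on, \emph{A general ergodic theorem}, Ann. of Math. 58 (1953), 182--191.

\bibitem[FN]{FN} K.~Fujiwara and A.~Nevo, \emph{Hardy--Littlewood maximal operator on spaces of exponential volume growth}, preprint, 2025.

\bibitem[HKZ]{HKZ} I.~de las Heras, B.~Klopsch and A.~Zozaya, \emph{The degree of commutativity of wreath products}, preprint, 2022.

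\bibitem[JR]{JR} A.~del Junco and J.~Rosenblatt, \emph{Counterexamples in ergodic theory and number theory}, Math. Ann. 245 (1979), 185--197.

\bibitem[Li]{Li} E.~Lindenstrauss, \emph{Pointwise theorems for amenable groups}, Invent. Math. 146 (2001), 259--295.

\bibitem[Lo]{Lo} K.~Loyd, \emph{A dynamical approach to the asymptotic behavior of the sequence $\Omega(n)$}, Ergodic Theory Dynam. Systems 43 (2023), 3685--3706.

\bibitem[MS]{MS} N.~Madras and G.~Slade, \emph{The Self-Avoiding Walk}, Birkh\"auser, 1993.

\bibitem[Ne]{Ne} A.~Nevo, \emph{Pointwise ergodic theorems for actions of groups}, Handbook of Dynamical Systems, Vol.~1B, Elsevier, 2006, 871--982.

\bibitem[NS]{NS} A.~Nevo and E.~M.~Stein, \emph{A generalization of Birkhoff's pointwise ergodic theorem}, Acta Math. 173 (1994), 135--154.

\bibitem[OW]{OW} D.~S.~Ornstein and B.~Weiss, \emph{Entropy and isomorphism theorems for actions of amenable groups}, J. Analyse Math. 48 (1987), 1--141.

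\bibitem[Pa]{Pa} W.~Parry, \emph{Growth series of some wreath products}, Trans. Amer. Math. Soc. 331 (1992), 751--759.

\bibitem[ST]{ST} M.~Stein and J.~Taback, \emph{Metric properties of Diestel--Leader groups}, Michigan Math. J. 62 (2013), 365--386.

\bibitem[Ta]{Ta} T.~Tao, \emph{Failure of the $L^1$ pointwise and maximal ergodic theorems for the free group}, Forum Math. Sigma 3 (2015), e27.

\bibitem[Te]{Te} R.~Tessera, \emph{Volume of spheres in doubling metric measured spaces and in groups of polynomial growth}, Bull. Soc. Math. France 135 (2007), 47--64.

\bibitem[Ya]{Ya} W.~Yang, \emph{Statistically convex-cocompact actions of groups with contracting elements}, Int. Math. Res. Not. (2019), 7259--7323.

\end{thebibliography}

\end{document}
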